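\documentclass{article}

\usepackage{fullpage}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{enumitem}
\setlist{itemsep=0pt, topsep=3pt}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=purple]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\calP}{{\mathcal{P}}}
\newcommand{\Real}{{\mathbb{R}}}
\newcommand{\Z}{{\mathbb{Z}}}
\newcommand{\E}{{\mathbb{E}}}

\title{A $\log^{5/2-o(1)} n$ Lower Bound on the Integrality Gap of\\ Flow LP for Group Steiner Tree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The Group Steiner Tree (GST) problem asks for a cheapest tree that connects a root to each of $k$ groups of vertices in an undirected $n$-vertex graph. Its standard relaxation is the flow LP. The integrality gap of this LP is $O(\log n\log k)$ on trees [Garg, Konjevod and Ravi], and a tree embedding gives $O(\log^2 n\log k)$ on general graphs. The best previous lower bound, $\Omega(\log^2 k)$ [Halperin et al.], already holds on trees. It has therefore been open whether the LP is any weaker on general graphs than on trees.

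We prove that it is weaker. We construct undirected instances with $k = n^{\Theta(1)}$ whose integrality gap is $\Omega\big(\log^{5/2} n/(\log\log n)^{3/2}\big)$. Hence no algorithm that is analyzed against the flow LP has ratio $O(\log n\log k)$ on general graphs. We also show that, as a function of $k$ alone, the gap is polynomial: it is $\Omega\big(k^{1/4}/\sqrt{\log k}\big)$. The second proof uses a threshold argument like the one by which Li and Laekhanukit obtained a polynomial gap for Directed Steiner Tree.
\end{abstract}

\section{Introduction}

In many network design tasks a client does not have to be reached at one prescribed place, and any of several access points will do. The \emph{Group Steiner Tree} (GST) problem, which Reich and Widmayer \cite{RW89} introduced for VLSI routing, models this situation. It contains both Set Cover and Steiner Tree, and it is one of the basic covering problems on graphs.

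An instance consists of an undirected graph $G=(V,E)$ with $n=|V|$, edge costs $c\in\Real_{\ge0}^E$, a root $r\in V$, and $k$ subsets of $V$ called \emph{groups}. A solution is a tree that contains $r$ and at least one vertex of every group. We want a solution of minimum cost.

Garg, Konjevod and Ravi \cite{GKR00} showed how to round the flow LP with a loss of $O(\log n\log k)$ when $G$ is a tree. They handled a general graph by first embedding it into a random tree. With the embedding of \cite{FRT04} this step costs a factor of $O(\log n)$, so the integrality gap is $O(\log^2 n\log k)$ in general. The loss on trees is essentially unavoidable. Halperin et al.\ \cite{HKKSW07} found trees on which the gap is $\Omega(\log^2k)$, and Halperin and Krauthgamer \cite{HK03} proved $\log^{2-\epsilon}k$-hardness on trees unless NP has quasi-polynomial time Las Vegas algorithms. Whether the factor lost in the embedding can be avoided became a well-known question; see \cite{GLL19}.

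This paper answers the question for the flow LP. The most direct way to avoid the factor would be to round the LP in $G$ itself. To our knowledge nothing ruled this out, because no general graph was known to have a larger gap than trees do. Even a gap of $O(\log^2 k)$ on all graphs was consistent with the known results.

\subsection{Our Results}

We show that the flow LP has integrality gap $\Omega\big(\log^{5/2}n/(\log\log n)^{3/2}\big)$. So at least the square root of the embedding loss, up to $\log\log n$ factors, is a defect of the LP itself, and no rounding algorithm can remove it. We also show that the gap is polynomial in $k$, so it has no upper bound of the form $\mathrm{polylog}(k)$. Theorems~\ref{thm:main} and~\ref{thm:k} give the formal statements. We do not determine the exact exponent of $\log n$, which now lies between $5/2$ and $3$.

Our bound in terms of $k$ borrows a device from the polynomial gap of Li and Laekhanukit \cite{LL22} for Directed Steiner Tree, which builds on an instance of Zosin and Khuller \cite{ZK02}. Their graph is highly symmetric, so that a uniform fractional solution is feasible. To bound integral solutions, they give each out-neighbor $u$ of the root a small set $J_u$ of terminals, which we call a \emph{kernel}, such that a subtree below $u$ collects very few terminals outside $J_u$. They label vertices and terminals by subsets of a ground set and define $J_u$ by a threshold on the overlap of two labels.

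In an undirected graph a subtree is not confined to the descendants of $u$. It can keep walking, and we need kernels that a walk is slow to leave. Subsets with a threshold have this property, and they give our bound in terms of $k$. That instance has exponential size.

For the bound in terms of $n$, we place $H\approx\log n/\log\log n$ levels of kernels on the \emph{same} edges. The graph projects onto a planar grid. A walk whose projection is nearly straight stays in small kernels, and to leave the kernel of a level it has to bend at the length scale of that level. Bends at different scales are orthogonal, so a walk of unit length can bend by only $O(\sqrt H)$ in total. The flow of a group, in contrast, needs just one scale of bending at each place, and all levels can share one uniform fractional solution.

\subsection{Related Work}

Ratios of order $\log^2$ on general graphs have been reached by methods other than rounding the flow LP. Chekuri and P\'al \cite{CP05} obtained $O(\log^2k)$ in quasi-polynomial time by recursive greedy, and Grandoni, Laekhanukit and Li \cite{GLL19} improved this to $O(\log^2k/\log\log k)$ with a lifted LP. Chalermsook et al.\ \cite{CDLV17} obtained $O(\log n\log k)$ for bounded treewidth with an LP derived from a dynamic program. Bartal and Mendel \cite{BM04} reduced the embedding loss for small aspect ratio by making several copies of each vertex. For recent polynomial-time progress on the related Submodular Orienteering problem, see \cite{Roh26}. Our bounds concern the flow LP and do not limit such methods.

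For Directed Steiner Tree the flow LP has gap $\Omega(\sqrt k)$ \cite{ZK02} and $\Omega(n^{0.0418})$ \cite{LL22}. Bamas \cite{Bam24} adapted the latter construction to the Santa Claus problem. These gaps do not carry over to undirected GST, whose gap is polylogarithmic in $n$.

We use several other known ideas. Groups generated by a critical branching process come from \cite{HKKSW07}. Our Lemma~\ref{lemma:hit} is a version of the bound of Lyons \cite{Lyo92} for percolation on trees, combined with the Nash-Williams inequality \cite{NW59}. The twisted grid in Section~\ref{sec:block} is a discrete relative of the Heisenberg group, where perturbations at many scales were superposed in \cite{NY22}, and its parallel copies resemble the spaces of Laakso \cite{Laa00}. That a curve of bounded length is flat at most scales, in a square-summable sense, goes back to Jones \cite{Jon90}. We prove everything that we need from these works.

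\section{Flow LP Relaxation for Group Steiner Tree}

For a group $g$, let $\calP_g$ be the set of simple paths from $r$ to a vertex of $g$. The relaxation \eqref{FLP} has a variable $x_e$ for each edge and a variable $f^g_P$ for each group $g$ and path $P\in\calP_g$.
\begin{align}
\min && \sum_{e\in E}c_ex_e \tag{FLP}\label{FLP}\\
\text{s.t.} && \sum_{P\in\calP_g}f^g_P&=1 &&\forall g\\
&& \sum_{P\in\calP_g:\,e\in P}f^g_P&\le x_e &&\forall g,\ \forall e\in E\\
&& x,f&\ge0.
\end{align}
We say that $x$ \emph{supports} a set of vertices if one unit of flow can be sent from $r$ to the set under the capacities $x$. Thus $x$ is feasible exactly when it supports every group. We will describe flows by random walks. If a random walk from $r$ ends in $g$ with probability at least $\rho$, and traverses each edge $e$ at most $x_e$ times in expectation, then $x/\rho$ supports $g$.

\begin{theorem}\label{thm:main}
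There is an infinite family of undirected instances with $k=n^{\Theta(1)}$ on which the integrality gap of \eqref{FLP} is $\Omega\big(\log^{5/2}n/(\log\log n)^{3/2}\big)$.
\end{theorem}

\begin{theorem}\label{thm:k}
There is an infinite family of undirected instances on which the integrality gap of \eqref{FLP} is $\Omega\big(k^{1/4}/\sqrt{\log k}\big)$.
\end{theorem}

Throughout, $[a]=\{0,1,\dots,a-1\}$, and the constants hidden in $O(\cdot)$ and $\Omega(\cdot)$ are absolute.

\paragraph*{Organization.} Section~\ref{sec:cube} proves Theorem~\ref{thm:k} with one level of kernels. Section~\ref{sec:multi} lists three properties of a graph with many levels and shows that they imply a large gap. Section~\ref{sec:block} builds a graph with these properties and so proves Theorem~\ref{thm:main}.

\section{Li-Laekhanukit Type Gap Instance}\label{sec:cube}

Let $\ell$ be a large even integer and let $m=\ell^2$. We fix sets $A_0,\dots,A_{\ell-1}\subseteq[m]$, to be chosen in Lemma~\ref{lemma:centers}, and write $d_i(B)=|B\triangle A_i|$ for $B\subseteq[m]$. The instance is as follows.
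\begin{itemize}
\item The vertices are the root $r$ and all subsets of $[m]$.
\item Two subsets that differ in one element are joined by a \emph{cube edge} of cost $1$. The root is joined to every subset by an edge of cost $\ell$.
\item For each $(i,j)\in[\ell]\times[\ell]$ there is a group $g_{i,j}=\{B: d_i(B)=m/2+j\}$. So $k=\ell^2$.
\end{itemize}

We first give a fractional solution. For $|j|\le\ell$ we have $\binom{m}{m/2+j}=\Theta(2^m/\ell)$. To reach $g_{i,j}$, pick $j'\in\{j-\ell+1,\dots,j\}$ uniformly, and go from $r$ to a uniform set $B$ with $d_i(B)=m/2+j'$. Then repeatedly toggle a uniform element outside $B\triangle A_i$, until $d_i(B)=m/2+j$. By symmetry, the current set is always uniform among the sets with its value of $d_i$. Hence each root edge is used with probability $O(2^{-m})$, and each cube edge with probability $O(\ell 2^{-m}/m)=O(2^{-m}/\ell)$. These bounds do not depend on the group. There are $2^m$ root edges and $m2^{m-1}$ cube edges, so the LP value is $O(\ell)$.

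To bound integral solutions, let $\theta=\sqrt{\ell\ln\ell}$ and define the kernel of a set $B$ by a threshold:
\[
J_B=\big\{(i,j)\in[\ell]\times[\ell]:\ |d_i(B)-m/2-j|\le\theta\big\}.
\]
Clearly $|J_B|\le\ell(2\theta+1)\le3\ell\theta$.

\begin{lemma}\label{lemma:centers}
The sets $A_i$ can be chosen so that every walk $B_0,B_1,\dots,B_\ell$ along cube edges meets at most $32\ell\theta$ groups $g_{i,j}$ with $(i,j)\notin J_{B_0}$.
\end{lemma}
\begin{proof}
Choose the $A_i$ independently and uniformly. For a walk, let $\rho_i=\max_s|d_i(B_s)-d_i(B_0)|$. The numbers $\rho_i$ depend on the walk only through its \emph{shape}, meaning the sequence of insertions and deletions that it performs. There are at most $(2m)^\ell$ shapes.

Fix a shape. Each difference $W=d_i(B_s)-d_i(B_0)$ is a sum of at most $\ell$ independent uniform signs. With $\zeta$ an independent standard Gaussian,
\[
\E\, e^{W^2/(4\ell)}=\E\, e^{\zeta W/\sqrt{2\ell}}\le\E\, e^{\zeta^2/4}=\sqrt2 .
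\]
So $\E\,e^{\rho_i^2/(4\ell)}\le\sqrt2\,\ell$. The $\rho_i$ are independent, so the expected sum of $\exp\big(\sum_i\rho_i^2/(4\ell)\big)$ over all shapes is at most $(2\ell^2)^\ell(\sqrt2\,\ell)^\ell\le\ell^{4\ell}$. Hence, for some choice of the $A_i$, every walk has $\sum_i\rho_i^2\le16\ell^2\ln\ell=16\ell\theta^2$.

An index $i$ contributes groups outside the kernel only if $\rho_i>\theta$. In that case it contributes at most $2\rho_i\le2\rho_i^2/\theta$ of them. Summing over $i$ proves the lemma.
\end{proof}

So a walk of length $\ell$ meets at most $35\ell\theta$ groups. Take a solution $T$ and delete $r$. Each remaining component has its own root edge of cost $\ell$. If the component has $q$ edges, its Euler tour is covered by at most $2q/\ell+1$ walks of length $\ell$. Altogether we need at most $2c(T)/\ell$ walks, and so $\ell^2\le70\,\theta\,c(T)$. The gap is therefore $\Omega(\ell/\theta)=\Omega(k^{1/4}/\sqrt{\log k})$, which proves Theorem~\ref{thm:k}. Since $n=2^k+1$, this instance is of no use for Theorem~\ref{thm:main}.

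\section{Multi-Level Gap Instance}\label{sec:multi}

Our main instance consists of copies of one undirected graph with edge costs, which we call the \emph{block}. The block comes with an even integer $H\ge4$, a positive integer $R$, and real numbers $t,\beta>0$. We require three properties. The first describes its hierarchical structure.
\begin{enumerate}[label=(P\arabic*)]
\item\label{P1} The vertices of the block are divided into nested \emph{cells} of levels $0,1,\dots,H$. The only cell of level $0$ is the whole block, and the cells of level $H$ are the single vertices. For $1\le i\le H$, the level-$i$ cells inside any level-$(i-1)$ cell are partitioned into $2R$ classes, called \emph{sheets} of level $i$. A sheet $\sigma$ of level $i$ has \emph{weight} $w(\sigma)=R^{-i}$.
\end{enumerate}
We identify a sheet with the union of its cells. For each cell $C$ we define a random set $S(C)\subseteq C$. If $C$ has level $H$, then $S(C)=C$. Otherwise $S(C)$ is the union of two independent \emph{draws}. A draw picks one of the $2R$ sheets of the next level inside $C$ uniformly, and returns the union of independent samples of $S(C')$ over the cells $C'$ that form this sheet. We write $S$ for the random set of the whole block.

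Let $I_H=\{1,3,\dots,H-3\}$. For $i\in I_H$, an \emph{$i$-kernel} of a subgraph $T$ is a family $J$ of sheets, each of level $i$ or $i+1$, that together contain all vertices of $T$. Its weight $w(J)$ is the total weight of its sheets. The other two properties are as follows.
\begin{enumerate}[label=(P\arabic*),start=2]
\item\label{P2} Join a root $r$ to every vertex of the block by an edge of cost $t$. In the resulting graph, some fixed vector $x$ of cost $O(t)$ supports $S$ with probability at least $1/2$.
\item\label{P3} Every tree $T$ in the block has $i$-kernels $J_i$, for $i\in I_H$, such that $\sum_{i\in I_H}w(J_i)\le\beta\,(1+c(T)/t)$.
\end{enumerate}

A tree with light kernels is unlikely to meet $S$.

\begin{lemma}\label{lemma:hit}
If $J_i$ is an $i$-kernel of $T$ for each $i\in I_H$, then $S$ meets $T$ with probability at most $\frac{80}{H^2}\sum_{i\in I_H}w(J_i)$.
\end{lemma}
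\begin{proof}
Let $p$ be this probability, and assume $p>0$. For a sheet $\sigma$, let $q(\sigma)$ be the probability that a draw meets $T$, given that it picks $\sigma$. Let $h(C)$ be the probability that one draw in the cell $C$ meets $T$; this is the average of $q$ over the $2R$ sheets that the draw can pick.

Let $\sigma$ have level $i<H$, and put $y=1-\prod_C(1-h(C))$, where $C$ ranges over the cells that form $\sigma$. Then $q(\sigma)=2y-y^2$. So $y\ge q(\sigma)/2$, and also $y\le\sum_Ch(C)$. It follows that
\begin{equation}\label{eq:step}
q(\sigma)+\frac{q(\sigma)^2}{4}\ \le\ 2y\ \le\ \frac1R\sum_{\sigma'\subseteq\sigma\text{ of level }i+1}q(\sigma').
\end{equation}
Let $U_i$ be the sum of $w(\sigma)q(\sigma)$ over all sheets of level $i$. A union bound over the two top draws gives $p\le U_1$. For $i\in I_H$, summing \eqref{eq:step} over the levels $i$ and $i+1$ gives
\begin{equation}\label{eq:gain}
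U_{i+2}\ \ge\ U_i+\frac14\sum_{\sigma\in J_i}w(\sigma)q(\sigma)^2 .
\end{equation}

Suppose that a level-$i$ sheet $\sigma$ is not in $J_i$. Then every level-$(i+1)$ sheet $\sigma'\subseteq\sigma$ with $q(\sigma')>0$ contains a vertex of $T$, and hence belongs to $J_i$. Applying \eqref{eq:step} to all such $\sigma$ yields $U_i\le\sum_{\sigma\in J_i}w(\sigma)q(\sigma)$. In particular $U_i\le w(J_i)$. By Cauchy--Schwarz and \eqref{eq:gain}, we get $U_{i+2}\ge U_i(1+\delta)$ with $\delta=U_i/(4w(J_i))\le1/4$. Therefore
\[
\frac1{U_i}-\frac1{U_{i+2}}\ \ge\ \frac{\delta}{(1+\delta)U_i}\ \ge\ \frac1{5w(J_i)} .
\]
Summing over $i\in I_H$, we obtain
\[
\frac1p\ \ge\ \frac1{U_1}\ \ge\ \sum_{i\in I_H}\frac{1}{5w(J_i)}\ \ge\ \frac{|I_H|^2}{5\sum_{i\in I_H}w(J_i)} .
\]
The lemma follows because $|I_H|=H/2-1\ge H/4$.
\end{proof}

\begin{lemma}\label{lemma:gap}
Suppose that a block on $N$ vertices satisfies \ref{P1} to \ref{P3}, and that $N$ is larger than a suitable constant. Then there is an instance with $k=N^3$ and $n=\Theta(N\log N)$ on which \eqref{FLP} has integrality gap $\Omega(H^2\log k/\beta)$.
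\end{lemma}
\begin{proof}
Take $D=\lceil64\ln k\rceil$ disjoint copies of the block, and join a common root $r$ to all their vertices by edges of cost $t$. Generate $k$ groups independently as follows. Each group selects each copy independently with probability $1/2$, and it contains an independent sample of $S$ in each selected copy.

Put the vector $x$ of \ref{P2} on every copy. For a fixed group, each copy can carry one unit of flow to the group with probability at least $1/4$. By the Chernoff bound, at least $D/8$ copies can do so, except with probability $e^{-D/32}\le k^{-2}$. So with probability at least $1-1/k$, putting $8x/D$ on every copy gives a feasible LP solution. Its cost is $O(t)$.

Now fix a tree $T\ni r$ of cost at most $tH^2\ln k/(160\beta)$. Let $p_b$ be the probability that a sample of $S$ in copy $b$ meets $T$. Each component $T'$ of $T-r$ lies in one copy and has its own root edge. So Lemma~\ref{lemma:hit} and \ref{P3} give
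\[
\sum_bp_b\ \le\ \frac{80\beta}{H^2}\sum_{T'}\Big(1+\frac{c(T')}t\Big)\ =\ \frac{80\beta}{H^2}\cdot\frac{c(T)}t\ \le\ \frac{\ln k}2 .
\]
A group misses $T$ with probability $\prod_b(1-p_b/2)\ge\exp(-\sum_bp_b)\ge k^{-1/2}$. Hence $T$ meets all groups with probability at most $e^{-\sqrt k}$. This event depends only on the vertex set of $T$. There are at most $2^n$ vertex sets, and $n=DN+1=o(\sqrt k)$. Thus, with positive probability, the LP value is $O(t)$ while every solution costs more than $tH^2\ln k/(160\beta)$.
\end{proof}

It remains to build a block with $\beta=O(\sqrt H)$ and $\log N=\Theta(H\log H)$.

\section{Instance with $\log^{5/2-o(1)}n$ Integrality Gap}\label{sec:block}

Let $H$ be a large even integer, and set
\[
M=H^3,\qquad R=H^5,\qquad Z=2H^2,\qquad L=M^2Z,\qquad Q=R+H^4=H^4(H+1).
\]
Note that $ZM=2R$, that $L=2RM$, and that $4M$ divides $R$. For $0\le i\le H$ let $t_i=Q^{H-i}$, and let $t=t_0$. Since $Q/R=1+1/H$, we have $R^{H-i}\le t_i\le3R^{H-i}$.

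Let $\varphi:\Real\to\Real$ be the triangle wave of period $4M$ with $\varphi(a)=|a-2M|-M$ on $[0,4M]$. It is $1$-Lipschitz and maps integers to integers. Moreover $|\varphi|\le M$, and the integral of $\varphi$ over any interval has absolute value at most $M^2$.

The \emph{twisted grid} $\Gamma$ has vertex set $[R]\times[R]\times\Z_L$ and two kinds of edges:
\[
(a,b,z)\sim(a+1,b,z),\qquad (a,b,z)\sim(a,b+1,z+\varphi(a)).
\]
For odd $i$ let $\Gamma_i=\Gamma$. For even $i$ let $\Gamma_i$ be $\Gamma$ with the roles of $a$ and $b$ exchanged. We split $\Z_L$ into $Z$ \emph{slabs}, each consisting of $M^2$ consecutive values. The block is defined as follows.
\begin{itemize}
\item A vertex is a sequence of $H$ \emph{entries} $(a_i,b_i,z_i,\kappa_i)\in[R]\times[R]\times\Z_L\times[M]$, for $i=1,\dots,H$. We call $\kappa_i$ the $i$-th \emph{copy index}. The vertex has
\[
\text{\emph{grid point} }\Big(\sum_ia_iR^{H-i},\ \sum_ib_iR^{H-i}\Big)\qquad\text{and}\qquad\text{\emph{position} }\Big(\sum_ia_it_i,\ \sum_ib_it_i\Big).
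\]
\item Two vertices are joined by an edge of \emph{level} $i$ if all of the following hold: their grid points are at distance $1$; their first $i-1$ entries agree; their triples $(a_i,b_i,z_i)$ are adjacent in $\Gamma_i$; and they have the same $z_j$ for all $j>i$. There is no condition on $\kappa_i,\dots,\kappa_H$.
\item The cost of an edge is the distance between the positions of its endpoints.
\item A level-$i$ cell is obtained by fixing the first $i$ entries. A level-$i$ sheet is obtained by fixing the first $i-1$ entries, the slab of $z_i$, and the copy index $\kappa_i$.
\end{itemize}

A level-$(i-1)$ cell contains $ZM=2R$ sheets of level $i$, so \ref{P1} holds. Each of these sheets is formed by $R^2M^2$ cells. The block has $N=(R^2LM)^H=(2H^{21})^H$ vertices.

Every edge lies above an edge of the $R^H\times R^H$ grid. Its level is the index of the first base-$R$ digit in which the two grid points differ. An edge of level $i$ costs $t_i-(R-1)\sum_{j>i}t_j$. For $i<H$ we have $(R-1)\sum_{j>i}t_j<Rt_{i+1}=\frac{H}{H+1}t_i$. So for every $i$,
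\begin{equation}\label{eq:length}
\text{the cost of a level-$i$ edge lies in }\Big(\frac{t_i}{H+1},\ t_i\Big].
\end{equation}

\subsection{The Fractional Solution}

We first route flow in one twisted grid. The flow changes $z$ by circling rectangles.

\begin{lemma}\label{lemma:route}
For every $i$ and every slab, there is a random walk in $\Gamma_i$, with at least one step, that has the following properties. It starts at a uniform vertex of the form $(a,a,z)$. It ends at a uniform vertex among those whose $z$ lies in the slab. It traverses each edge $O(1/(RL))$ times in expectation.
\end{lemma}
\begin{proof}
By symmetry we may assume $\Gamma_i=\Gamma$. For $(a,b)\in[R]^2$ let
\[
a_0=4M\lfloor a/(4M)\rfloor+(a\bmod M),\qquad b_0=2M\lfloor b/(2M)\rfloor+(b\bmod M).
\]
Consider the square with opposite corners $(a_0,b_0)$ and $(a_0+M,b_0+M)$. The point $(a_0,b)$ is one of its corners. The \emph{loop} of $(a,b)$ walks along row $b$ to this corner, goes once around the square, and returns along row $b$. The square is traversed upwards in column $a_0$ and downwards in column $a_0+M$. In $\Gamma$, the loop changes $z$ by $M(\varphi(a_0)-\varphi(a_0+M))=M^2$.

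A horizontal edge of the $R\times R$ grid is used only by loops from $2$ rows and $4M$ columns. A vertical edge is used only by loops from $4$ columns and $2M$ rows. Each loop uses an edge at most three times. For each such use, exactly one starting value of $z$ leads to a given edge of $\Gamma$ above it. So the loops from all the vertices of $\Gamma$ together traverse any edge of $\Gamma$ only $O(M)$ times.

The walk first moves from $(a,a,z)$ along its row to a uniform column. This uses each edge with probability at most $1/(RL)$, and it ends at a uniform vertex of $\Gamma$. The walk then repeats the loop of its current point, at least once and at most $Z$ times, until $z$ lies in the slab. The loops preserve $(a,b,z\bmod M^2)$, so the end is uniform in the slab. For the same reason, the expected number of loops started at a given vertex is at most $1/(R^2M^2)$. The loops therefore add a load of $O(1/(R^2M))=O(1/(RL))$ to each edge.
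\end{proof}

We now run this walk once for each level. The copy indices let the flow of one level bypass the cells in which the later levels are routed, so the loads of the $H$ levels do not add up.

\begin{lemma}\label{lemma:P2}
The block satisfies \ref{P2}.
\end{lemma}
\begin{proof}
Call a vertex \emph{diagonal} if $a_i=b_i$ for all $i$. Put $x^\circ_e=(RLM)^{-H}$ on the root edges of the $(RLM)^H$ diagonal vertices, and $0$ on the other root edges. Put
\[
x^\circ_e=(RLM)^{-H}M^{-(H-j+1)}
\]
on each edge $e$ of level $j$. A grid edge of level $j$ has $(LM)^HM^{H-j+1}$ edges above it, so their total value is $R^{-H}$. The grid has $2R^H$ rows and columns, and each of them has total cost less than $t$. Hence $x^\circ$ costs at most $3t$. We show that a constant multiple of $x^\circ$ supports $S$ with probability at least $1/2$.

\medskip\noindent\emph{Reached cells.} Fix all the draws that generate $S$. The whole block is \emph{reached}. A reached cell of level less than $H$ is \emph{regular} if its two draws pick sheets with different copy indices. The other $M-2$ indices are then \emph{free} in this cell, and the cells that form the two sheets are declared reached. The two sheets are disjoint, so each reached cell of level less than $H$ has a single pair of draws. Reached cells of level $H$ are vertices of $S$.

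\medskip\noindent\emph{The walk.} The walk has phases $1,\dots,H$. It gives up whenever it is about to enter a reached cell of level less than $H$ that is not regular. At the start of phase $i$ it is in a regular cell $C$ of level $i-1$, and the following invariant holds conditioned on $C$:
\begin{quote}
The values $a_j=b_j$, $z_j$ and $\kappa_j$ for $j\ge i$ are independent. They are all uniform, except that $\kappa_i$ is uniform among the free indices of $C$.
\end{quote}
We establish the invariant for $i=1$ by leaving $r$ for a uniform diagonal vertex with free $\kappa_1$. This uses each root edge $e$ with probability $O(x_e^\circ)$.

In phase $i$ we choose one of the two drawn sheets of $C$ uniformly. From the current triple $(a_i,a_i,z_i)$ we run the walk of Lemma~\ref{lemma:route} to the slab of this sheet. Each step in $\Gamma_i$ is carried out in the block by $R^{H-i}$ consecutive grid steps in the same direction. One of these has level $i$ and the others have larger levels. Together they restore $a_j$ and $b_j$ for all $j>i$.

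The edges of the block determine how the $z_j$ change, so it remains to specify the copy indices. On an edge of level $j$, we pick new values of $\kappa_j,\dots,\kappa_H$ independently and uniformly, subject to two rules.
\begin{itemize}
\item The index $\kappa_i$ is picked among the free indices of $C$, except on the level-$i$ edge of the last $\Gamma_i$-step. There it is set to the copy index of the chosen sheet, and the walk enters a reached cell $C'$ of level $i$.
\item On that edge and afterwards, $\kappa_{i+1}$ is picked among the free indices of $C'$, if $i<H$.
\end{itemize}
For $j>i$, the phase shifts $z_j$ by an amount that depends only on the path in the grid, and this path is independent of $z_{i+1},\dots,z_H$. So the invariant is maintained. The cell $C'$ is uniform among the $2R^2M^2=RLM$ cells of the two sheets. Hence the walk enters any given regular cell of level $i-1$ with probability $(RLM)^{-(i-1)}$.

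If the walk never gives up, it ends in $S$. Averaged over the draws, each cell that it is about to enter fails to be regular with probability $1/M$. So it gives up with probability at most $H/M$. By Markov's inequality, with probability at least $1/2$ over the draws, the walk ends in $S$ with probability at least $1/2$.

\medskip\noindent\emph{The load.} Fix an edge $e$ of level $j$, and a direction from $u$ to $u'$. Let $d(u)$ be the largest level of a reached cell that contains $u$. Before entering $C'$, phase $i$ visits only vertices with $d=i-1$, because $\kappa_i$ is free. After entering $C'$ it visits only vertices with $d=i$. So at most two phases can traverse $e$ from $u$ to $u'$, and it suffices to bound the load of one phase $i$. We may assume $i\le j$.

The walk must be in the level-$(i-1)$ cell of $u$, which has probability at most $(RLM)^{-(i-1)}$. Condition on this, on the chosen sheet, and on the walk in $\Gamma_i$. A $\Gamma_i$-step can traverse $e$ only if it is incident to the triple $(a_i,b_i,z_i)$ of $u$. It then does so at most once, and only if the following three things happen.
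\begin{enumerate}[label=(\alph*)]
\item It runs along the grid row or column of $e$. This has probability at most $R^{-(H-i)}$.
\item The values $z_{i+1},\dots,z_H$ match those of $u$. This has probability $L^{-(H-i)}$.
\item The current indices $\kappa_i,\dots,\kappa_H$ match those of $u$, and the new indices $\kappa_j,\dots,\kappa_H$ match those of $u'$.
\end{enumerate}
The indices in (c) are independent, and each is uniform on at least $M-2$ values. The only exception is that, in the last $\Gamma_i$-step, one of them may be fixed. Since $(1-2/M)^{-2H}=O(1)$, event (c) has probability $O(M^{-(H-i+1)-(H-j+1)})$, or $M$ times this bound in the last step.

The graph $\Gamma_i$ has maximum degree $4$. By Lemma~\ref{lemma:route}, the expected number of steps incident to a given triple is $O(1/(RL))$. The last step is incident to it with probability at most $5/(R^2M^2)=10/(RLM)$, which makes up for the extra factor $M$. So the load of the phase on $e$ is at most
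\[
(RLM)^{-(i-1)}\cdot O\Big(\frac1{RL}\Big)\cdot(RL)^{-(H-i)}\cdot M^{-(H-i+1)-(H-j+1)}=O(x^\circ_e).\qedhere
\]
\end{proof}

\subsection{The Kernels}

Fix a tree $T$ in the block. Follow an Euler tour of $T$, spending time $c_e$ on each traversal of an edge $e$. Then stay at the last vertex until time $\Lambda$, the smallest positive multiple of $t$ that is at least $2c(T)$. Thus $\Lambda\le2c(T)+t$. Let $\gamma(\tau)=(\xi(\tau),\eta(\tau))\in\Real^2$ be the position at time $\tau\in[0,\Lambda]$, interpolated linearly along edges. Its speed is at most $1$.

The next lemma says that the tour stays in few sheets as long as $\gamma$ is nearly straight.

\begin{lemma}\label{lemma:trap}
Let $i$ be odd and let $|\lambda|\le1$. Split a time interval $I$ of length $H^4t_i$ into $M$ parts of length $Ht_i$, and let $(\Delta\xi_s,\Delta\eta_s)$ be the displacement of $\gamma$ in part $s$. Then the vertices visited during $I$ lie in level-$i$ sheets of total weight at most
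\[
R^{-H}\Big(\sum_s|\Delta\eta_s-\lambda\Delta\xi_s|+O(|I|/H)\Big).
\]
For even $i$ the same holds with $\xi$ and $\eta$ exchanged.
\end{lemma}
\begin{proof}
The two cases are symmetric, so let $i$ be odd. By \eqref{eq:length}, an edge of level less than $i$ costs more than $t_{i-1}/(H+1)=|I|$. So the vertices visited during $I$ lie in one cell of level $i-1$, and between these visits the tour uses only edges of level at least $i$.

Move the origin to the lower left corner of this cell, and measure both time and length in units of $t_i$. Between the first and the last visit in $I$, let $a,b,z$ denote the values $a_i,b_i,z_i$ at the most recently visited vertex. Then $a=\xi+O(1)$ and $b=\eta+O(1)$. The value $z$ changes only on edges of level $i$, and there it changes by $\varphi(a)$ times the change in $b$. We add up these changes in $\Z$, without reducing modulo $L$.

Take two visits in $I$, and cut the time between them at the endpoints of the parts. Consider one of the resulting pieces. It lasts for time at most $H$. Let $\xi_0$ be the value of $\xi$ at its start, and let $(\Delta\xi,\Delta\eta)$ be its displacement. By \eqref{eq:length}, the piece completes $O(H^2)$ edges of level $i$, and on each of them $\varphi(a)=\varphi(\xi_0)+O(H)$. The net change in $b$ is $\Delta\eta+O(1)$. As $|\varphi|\le M=H^3$, the change in $z$ is
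\[
\varphi(\xi_0)\Delta\eta+O(M)\ =\ \varphi(\xi_0)(\Delta\eta-\lambda\Delta\xi)+\lambda\int_{\xi_0}^{\xi_0+\Delta\xi}\varphi(y)\,dy+O(M).
\]
Here we used that the integral equals $\varphi(\xi_0)\Delta\xi+O(H^2)$.

Now sum over the at most $M$ pieces. The integrals combine into a single integral, of absolute value at most $M^2$. At most two pieces are not whole parts, and the first term is $O(MH)$ for each of those. Writing $F=\sum_s|\Delta\eta_s-\lambda\Delta\xi_s|$ in the rescaled units, we find that $z$ changes by at most $MF+O(M^2)$ between any two visits.

So the visited vertices lie in at most $F/M+O(1)$ slabs. Each slab accounts for $M$ sheets of the cell, which gives total weight at most $R^{-i}(F+O(M))$. To return to the original units, use $R^{-i}\le R^{-H}t_i$ and $Mt_i=|I|/H$.
\end{proof}

\begin{lemma}\label{lemma:P3}
The block satisfies \ref{P3} with $\beta=O(\sqrt H)$.
\end{lemma}
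\begin{proof}
For $0\le j\le H$, split $[0,\Lambda]$ into intervals of length $t_j$. These partitions are nested. Let $v_j(\tau)\in\Real^2$ be the average velocity of $\gamma$ over the interval of length $t_j$ that contains $\tau$. The function $v_j$ is the orthogonal projection of $\gamma'$ in $L^2$ onto the functions that are constant on these intervals. So the differences $v_{i+1}-v_{i-1}$ for $i\in I_H$ are mutually orthogonal, and
\begin{equation}\label{eq:orth}
\sum_{i\in I_H}\int_0^\Lambda\|v_{i+1}-v_{i-1}\|_2^2\ \le\ \int_0^\Lambda\|\gamma'\|_2^2\ \le\ \Lambda .
\end{equation}

Fix $i\in I_H$. We build $J_i$ by treating each interval of length $t_{i-1}$ separately. Let $(\mu,\nu)$ be the value of $v_{i-1}$ on the interval.
\begin{itemize}
\item If $|\mu|\ge|\nu|$, let $\lambda=\nu/\mu$, or $\lambda=0$ if $\mu=0$. Cut the interval into intervals of length $H^4t_i$, and apply Lemma~\ref{lemma:trap} at the odd level $i$ to each of them.
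\item Otherwise let $\lambda=\mu/\nu$. Cut the interval into intervals of length $H^4t_{i+1}$, and apply Lemma~\ref{lemma:trap} at the even level $i+1$ to each of them.
\end{itemize}
Let $J_i$ consist of all the sheets obtained. The tour visits every vertex of $T$, so $J_i$ is an $i$-kernel.

In both cases, each part $P$ in Lemma~\ref{lemma:trap} is a union of intervals of the partition of length $t_{i+1}$. Its displacement is therefore $\int_Pv_{i+1}$. In the first case $(-\lambda,1)$ is orthogonal to $v_{i-1}$, and so
\[
|\Delta\eta-\lambda\Delta\xi|=\Big|\int_P\big\langle(-\lambda,1),\,v_{i+1}-v_{i-1}\big\rangle\Big|\le\sqrt2\int_P\|v_{i+1}-v_{i-1}\|_2 .
\]
In the second case the same bound holds for $|\Delta\xi-\lambda\Delta\eta|$. Hence
\[
w(J_i)\le R^{-H}\Big(\sqrt2\int_0^\Lambda\|v_{i+1}-v_{i-1}\|_2+O(\Lambda/H)\Big).
\]
We have $|I_H|\le H/2$. By Cauchy--Schwarz and \eqref{eq:orth}, these integrals sum over $i\in I_H$ to at most $\sqrt{\Lambda H/2}\cdot\sqrt\Lambda$. So $\sum_iw(J_i)=O(\sqrt H\,\Lambda/R^H)$. This is $O(\sqrt H)\cdot(1+c(T)/t)$, because $\Lambda\le2c(T)+t$ and $R^H\ge t/3$.
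\end{proof}

By Lemmas~\ref{lemma:P2} and~\ref{lemma:P3}, we can apply Lemma~\ref{lemma:gap} with $\beta=O(\sqrt H)$. It gives an instance with $k=n^{\Theta(1)}$ and integrality gap $\Omega(H^{3/2}\log k)$. Since $N=(2H^{21})^H$, both $\log n$ and $\log k$ are $\Theta(H\log H)$, and so $H=\Theta(\log n/\log\log n)$. The gap is thus $\Omega\big(\log^{5/2}n/(\log\log n)^{3/2}\big)$, and Theorem~\ref{thm:main} is proved.

\paragraph{Remark} A vertical line in $\Gamma$ can change $z$ at full speed without bending. This is why we exchange $a$ and $b$ at every second level, and why a kernel may use sheets of two consecutive levels.

\section{Future Directions}

The integrality gap of \eqref{FLP} is now known to lie between $\log^{5/2-o(1)}n$ and $O(\log^3n)$ when $k$ is polynomial in $n$. A block as in Section~\ref{sec:multi} with $\beta=H^{o(1)}$ and $\log N=H^{1+o(1)}$ would show that the analysis of \cite{GKR00} is essentially tight. We suspect that the exponent $5/2$ is the true one, because a sum of $H$ flows with random signs costs only $\sqrt H$ times their common capacity bound. We do not know how to turn this observation into a rounding algorithm. It is also open where the gap lies between $k^{1/4-o(1)}$ and the trivial bound $k$.

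\end{document}
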